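\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}

\renewcommand{\o}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}

\begin{document}

\title{Regular alterations in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $X$ be an integral Noetherian scheme. An {\it alteration} of $X$ is a
proper, surjective, generically finite morphism $Y\to X$ with $Y$ integral.
It is called {\it regular} if $Y$ is a regular scheme. De~Jong \cite{dJ96}
proved that every variety has a regular alteration.

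For a general Noetherian scheme there are two obstructions to improving the
singularities. The property one wants may fail on every open subset of some
subscheme, or it may be destroyed by completion. Koll\'ar
\cite[Thm.~4]{Kol} shows that for Serre's condition $S_2$ there are no other
obstructions. Kawasaki and \v{C}esnavi\v{c}ius \cite{Kaw, Ces} treat the
Cohen--Macaulay property. For regularity the two conditions are the following.

\begin{defn}
A Noetherian scheme $X$ is {\it quasi-excellent} if
\begin{enumerate}
\item every scheme of finite type over $X$ has open regular locus and
\item the maps $\o_{X,x}\to\hat\o_{X,x}$ have geometrically regular fibers.
\end{enumerate}
\end{defn}

Grothendieck showed that these are necessary for resolution of singularities
and asked whether they are sufficient \cite[IV.7.9]{EGA}. We prove the version
for alterations, as long as only finitely many primes are involved.

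\begin{thm}\label{main.thm}
Let $X$ be an integral, separated, quasi-excellent scheme of finite dimension
and $\Sigma$ a finite set of primes. Then there is a projective alteration
$Y\to X$ such that $Y$ is regular at every point whose residue characteristic
is in $\Sigma\cup\{0\}$.
\end{thm}

In particular, every excellent local domain has a regular alteration, and so
does every finite dimensional, excellent domain over $\z_{(p)}$. Nothing is
assumed about the residue fields, and the rings need not be Henselian.
We also get a characterization.

\begin{thm}\label{char.thm}
Let $X$ be a separated Noetherian scheme of finite dimension that has only
finitely many residue characteristics. Then these conditions are equivalent.
\begin{enumerate}
\item Every integral, separated scheme of finite type over $X$ has a regular,
projective alteration.
\item Every integral scheme that is finite over $X$ has a regular alteration.
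\item $X$ is quasi-excellent.
\end{enumerate}
\end{thm}

\begin{say}[Plan of the proof]
By Noetherian induction we may assume that the singularities lie over one point
$x\in X$. We must remove them without creating new ones elsewhere. So we
multiply by some projective spaces, change only the fiber over $x$, and aim for
singularities that are toroidal outside a subset of very large codimension. A
general complete intersection then misses that subset.

For this we adjoin approximate $q$th roots of unity and of the coordinates,
where $q$ is a large power of the residue characteristic $p$. The errors are
new variables. After a blow-up, and up to a precision that grows with $q$, the
result is smooth over a blow-up of an affine space of characteristic $p$ that
does not depend on $q$. Sections 1--2 solve the problem for this affine space,
invariantly under the ambiguity in the choice of the roots. Section 3 carries
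the solution back, and Section 4 makes it global.
\end{say}

\begin{say}[Earlier work and what is added here]
Regular alterations are known for schemes of finite type over a quasi-excellent
base of dimension $\leq 3$; see \cite{dJ97, CP, Tem17}. Temkin \cite{Tem08}
resolves quasi-excellent ${\mathbb Q}$-schemes. For every quasi-excellent scheme
Gabber \cite[Exp.~VII]{ILO} gives a covering by finitely many regular schemes,
but these are not proper over $X$. Theorem \ref{main.thm} gives a single proper
one.

Several ideas below are borrowed. Fibering in curves is de~Jong's method, and
the induction on $X$ follows \cite{Tem08}. Making a bad locus small and then
avoiding it goes back to Godeaux and Serre; compare \cite{KV}. Lemma
\ref{quot.lem} is related to a criterion of \cite{KiL}. The passage to
characteristic $p$ is a finite level form of tilting, and Lemma \ref{witt.lem}
is a variant of the approximation lemmas of \cite{Sch, KeL}. Jacobian criteria
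with $p$-derivations are in \cite{Sai, HJ}, and $p$th power coefficients are
used for Bertini theorems in \cite{Poo}. The main points added here are Theorem
\ref{charp.thm} and its transfer in Section 3. The latter needs only that the
given scheme be regular, not smooth over some base, away from $x$.

Two limitations should be stated. We do not handle infinitely many primes at
once, because of Lemma \ref{bertini.lem}. We also do not make the preimage of a
given closed subset into a normal crossing divisor.
\end{say}

\section{Invariant models and norms}

\begin{say}[Valued points and models]\label{models.say}
Let $S$ be a reduced, excellent, quasi-affine scheme and $h\in\o(S)$ a
non-zerodivisor such that $S[1/h]$ is normal. A {\it valued point} is a morphism
$\spec\o_K\to S$ with $0<|h|<1$, where $K$ is a complete, algebraically closed
field with a rank 1 valuation. We enlarge $K$ freely. The image of the closed
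point is the {\it center}. For a finite set or an ideal $I$ of functions, $|I|$
is the maximum of their absolute values.

Let $\Pi$ be a product of projective spaces, possibly a point. A {\it system}
on $S\times\Pi$ is a finite set $f$ of forms of the same positive multidegree,
with coefficients in $\o(S)[1/h]$, whose $\o(S)$-span contains $h^L$ times
every monomial, for some $L$. Its {\it model} $Z(f)$ is the normalization of
the closure of $S[1/h]\times\Pi$ under the embedding into $S\times\p^l$ given by
$f$. We use the following without comment.
\begin{enumerate}
\item On a normal scheme, a function that is regular off $(h=0)$ and is bounded
by 1 at the valued points is regular. (Use the divisorial valuations.)
\item Hence $Z(f)$ depends only on the function $|f|$, up to taking powers. We
usually write $f$ for $|f|$. Products of systems are systems, and $Z(fg)$ is
the normalized join of $Z(f)$ and $Z(g)$.
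\item If a set of forms satisfies $|f|\geq |h|^L\cdot|\mbox{monomials}|$, then
adding $h^L$ times the monomials makes it a system and does not change $|f|$.
\item Let $S$ be integral and the $g_i$ algebraic over its function field. Let
$N(g_1,\dots,g_l)$ be the ideal of coefficients of the norm of $\sum T_ig_i$,
cleared of denominators. If it is principal on a normal scheme then, by Gauss's
lemma, $(g_1,\dots,g_l)$ is invertible on the normalization in the field
generated by the $g_i$.
\end{enumerate}
\end{say}

\begin{say}[Toroidal points]\label{tor.say}
A point is {\it toroidal} if the scheme is log regular there, with boundary
$(h=0)$. That is, its strict local ring $\o$ has a {\it chart} $Q\to\o$: here
$Q$ is a fine, saturated, sharp monoid, its elements are invertible exactly off
$(h=0)$, and $\o/(Q^+)$ is regular of dimension $\dim\o-\operatorname{rank}Q$,
where $Q^+=Q\setminus\{1\}$.

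We use the following facts; see \cite{Kat, Niz}. Toroidal points are normal. On
a quasi-excellent scheme they form an open set, and the property is local in
the smooth topology. It ascends along log smooth morphisms. A function that is
invertible off $(h=0)$ is a unit times an element of $Q$. A toroidal scheme is
resolved by a blow-up with center in the boundary. Finally,
$\dim\o\leq\dim\o/(Q^+)+\operatorname{rank}Q$ for every local homomorphism from
$Q$ to a Noetherian local ring $\o$.

\medskip
{\it Claim \ref{tor.say}.1.} Let $\o_1,\o$ be strict local rings of the same
dimension, each with a non-zerodivisor $h$, and let $\o_1$ be toroidal. Let
$\o_1\to\o/h^L$ be a local homomorphism that sends $h$ to $h$ and is surjective
modulo $h$. If $L$ is large, depending only on $Q$ and on the class of $h$ in
$Q$, then $\o$ is toroidal.
\medskip

Proof. Choose a basis of $Q^{\rm gp}$ inside $Q$ and lift it to $\o$.
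Divisibility relations between divisors of $h^{L-1}$ persist under lifting, so
we get $Q\to\o$, and $h$ is still a unit times an element of $Q^+$. Thus
$\o/(Q^+)$ is a quotient of the regular ring $\o_1/(Q^+)$. By the dimension
inequality they are equal. \qed
\end{say}

\begin{say}[An equivalence relation]\label{rel.say}
Until the end of Section 2, $k$ is a field of characteristic $p$ with a
$p$-basis $\{b_\alpha\}$, possibly infinite, and $n\geq2$ is a multiple of
$p-1$. Take variables $t,v_1,\dots,v_N$ and set
$$
h:=v_1,\quad \epsilon:=1+t\qtq{and} S_j:=\spec k[t/h,v_1,\dots,v_j].
$$
The torus $T={\mathbb G}_m^2$ fixes $t$ and acts on each $v_i$ by a character,
which is nontrivial for $h$. At a valued point, and for $|v|\leq1$, define the
{\it radii}
$$
r(v):=\min_{i\geq0}\frac{|h|^{np^i}}{|v|^{p^i-1}|t|^{i(p-1)p^{i-1}}},\qquad
r_t:=\min\Bigl\{|h|^{\frac{np}{p-1}},\
\min_{i\geq1}\frac{|h|^{np^i}}{|t|^{(i(p-1)-1)p^{i-1}}}\Bigr\}.
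$$
These formulas are explained by (\ref{V.say}.2). Since $|t|\leq|h|$, only
$i\leq2n+1$ matters. So the reciprocals of the radii are systems. Let $\psi_0$
be the product of the reciprocals of $r_t, r(1), r(v_1),\dots,r(v_j)$.

Since $k$ is formally \'etale over ${\mathbb F}_p[b_\alpha]$, we can move a
valued point by changing the values of the $b_\alpha$ by amounts $\leq|h|$. We
use three kinds of moves.
\begin{enumerate}
\item {\it Translations} $w\mapsto w+\delta$, which change $t, v_i, b_\alpha$
by at most $r_t, r(v_i), r(1)$.
\item The profinite group $\Gamma$ of substitutions $\epsilon\mapsto\epsilon^a$,
$v_i\mapsto\epsilon^{a_i}v_i$, $b_\alpha\mapsto\epsilon^{a_\alpha}b_\alpha$,
where $a\in\z_p^*$ and $a_i,a_\alpha\in\z_p$.
\item The action of $\tau\in T(\o_K)$.
\end{enumerate}
All of them preserve $|h|$ and the radii. (If $|t|\leq|h|^{np/(p-1)}$ then every
radius equals its first term, and so does $r(v)$ if $|v|\leq|h|^n$.) Since
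$r_t\leq r(1)\leq r(v)$, the group $\Gamma$ carries translates to translates.
Thus $w\sim\tau\gamma(w+\delta)$ is an equivalence relation.

We always let $T$ act diagonally on the homogeneous coordinates $\xi$ of $\Pi$.
A function $f(w,\xi)$ is {\it invariant} if
$f\bigl(\tau\gamma(w+\delta),\tau\xi\bigr)=f(w,\xi)$. For example, $\psi_0$ is
invariant.

A {\it Gauss point} of $w$ is $w^\dagger=\tau(w+\delta)$, over a larger field,
where the coordinates of $\tau$, and those of $\delta$ rescaled by the radii,
have algebraically independent reductions. A point of a model is {\it general}
if it is the center of some $(w^\dagger,\xi)$, with $\xi$ arbitrary.
\end{say}

For a finite set $g$ of forms of the same multidegree put
$$
g^\dagger(w,\xi):=|g|(w^\dagger,\tau\xi)\qtq{and}
g^{\sup}(w,\xi):=\sup_{\gamma\in\Gamma}g^\dagger(\gamma w,\xi).
$$
Thus $g^{\sup}$ is the supremum of $|g|$ over the equivalence class.

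\begin{lem}\label{sup.lem}
Assume that $g^\dagger\geq|h|^L\cdot|\mbox{\rm monomials}|$ for some $L$. This
is automatic if $\Pi$ is a point and $g\neq0$. Then, for $a\gg0$,
$\psi_0^ag^\dagger$ is a system. It has finitely many $\Gamma$-conjugates and
these are systems too. In particular, $\psi_0^ag^{\sup}$ is an invariant system.
\end{lem}

Proof. We may assume that the coefficients are in $k[t,v]$. By Taylor's formula
$g^\dagger=\max|\partial^{[\mu]}g'|\,r^\mu$, where $g'$ runs through the
$T$-homogeneous parts of $g$ and $\partial^{[\mu]}$ through the Hasse
derivatives in $t,v_i,b_\alpha$. A nonzero polynomial has a Hasse derivative in
$k^*$, which gives the lower bound when $\Pi$ is a point. The radii are
$\leq|h|$, so by the lower bound only finitely many $\mu$ matter. This proves
the first claim. For the rest, note that $\Gamma$ acts on $\o(S_j)/h^{L'}$, for
every $L'$, with open stabilizers. \qed

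\begin{cor}\label{princ.cor}
For every nonzero ideal $I\subset\o(S_j)$ there is an invariant system $\psi$
on $S_j$ with the following property. Near any general point of a model
dominating $Z(\psi)$ we have $|I|=I^\dagger$, and $I$ is generated by one
function that is invertible off $(h=0)$.
\end{cor}

Proof. Let $\psi$ be the product of $\psi_0$ and of the conjugates of
$\psi_0^aI^\dagger$. Locally on the model $I^\dagger=|\kappa|$, where $\kappa$
is invertible off $(h=0)$. Since $|I|\leq I^\dagger$, we have
$I\subset(\kappa)$. At a Gauss point $|I|=I^\dagger$, so $I=(\kappa)$ at its
center. \qed

\begin{say}[Norms]\label{norm.say}
A {\it norm} of rank $e$ on $S=S_j$ consists of a finite Galois extension
$F/k(S)$, a nonzero ideal $J\subset\o(S)$, and a Galois stable vector bundle
$E\subset F^e$ on the normalization in $F$ of the blow-up of $J$, such that
$E=\o^e$ off $V(J)$. At a valued point with $|J|\neq0$, $E$ is the unit ball of
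a norm $\|\ \|$ on $K^e$. We call the norm {\it invariant} if, for a given
diagonal action of $T$ on $\A^e$, $\|\xi\|$ extends to an invariant function on
all valued points.

\medskip
{\it Claim \ref{norm.say}.1.} For an invariant norm, $\psi_1\|\xi\|^{M_1}$ is a
system, for some $M_1>0$ and some invariant system $\psi_1$ on $S$.
\medskip

Proof. Evaluating at Gauss points shows that $\|\xi\|\geq|h|^L|\xi|$. A twist
of $E^*$ by a power of $J$ is globally generated. Taking the norm of a generic
section, we get forms $g$ and an ideal $I$ such that $|g|=|I|\cdot\|\xi\|^{M_1}$.
Then $g^{\sup}=I^{\sup}\|\xi\|^{M_1}$ and Lemma \ref{sup.lem} applies. \qed
\medskip

Let $z$ be a point of a model $Z$ where $J$ is principal. A {\it frame} at $z$
is a basis of $k(Z)^e$ that is a basis of $E$ over the normalization of
$\o_{Z,z}$ in $F\cdot k(Z)$.
\end{say}

\begin{say}[Adding frames]\label{frame.say}
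Fix $c\geq0$, an invariant norm and invariant functions $\phi_1,\dots,\phi_l$ on
$S_j$. Let $\psi$ be an invariant system on $S_j$ such that
\begin{enumerate}
\item $\psi/\psi_1$ and the $\psi/\phi_i$ are systems,
\item locally on $Z(\psi)$, $\phi_i=|\kappa_i|$ with $\kappa_i$ invertible off
$(h=0)$, and
\item $\psi$ satisfies Corollary \ref{princ.cor} for $J$.
\end{enumerate}
Consider the projective space whose coordinates form $c+1$ groups. Each group
consists of $e$ vectors $\xi_1,\dots,\xi_e\in\A^e$ and scalars
$\lambda_1,\dots,\lambda_l,\mu$ of $T$-weight 0. For a multiple $M$ of $M_1$ set
$$
\chi:=\max\bigl\{\|\xi_i\|,\ |\lambda_i|\,\phi_i^{-1/M},\ |\mu|\bigr\},
$$
the maximum being over all groups. Then $(\psi\chi)^M$ is an invariant system.
It defines a model $Z\to B$ over any model $B$ that dominates $Z(\psi)$.

Let $b\in B$ be general. Over a finite cover of $\spec\o_{B,b}$, $\chi$ is the
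norm of a vector bundle, and the corresponding projective bundle is a finite
cover of $Z$. Let $z\in Z$ be a point over $b$ of codimension $\leq c$. Since
there are $c+1$ groups, one of the $\mu$, one copy of each $\lambda_i$, and one
of the $e$-tuples generate their summands at $z$. After dividing by $\mu$, this
tuple is a frame $g$ at $z$ and $|\lambda_i|^M=\phi_i$. Expressing the other
coordinates in terms of these, we see that near $z$, $Z$ is open in the product
of an affine space with a normal scheme $\Omega$ whose function field is
$k(B)(g,\lambda_1,\dots,\lambda_l)$.

Here is a description of $\Omega$. Let $\o$ be the strict local ring at $b$,
$\o'$ a factor of its normalization in $F$, and $H$ the group such that
$\o=(\o')^H$. Let ${\mathbf e}$ be a basis of $E$ over $\o'$ and
$g':={\mathbf e}^{-1}g$. Then, over $\o$, we have $\Omega=\Omega'/H$, where
$\Omega'$ is the normalization of
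$$
\spec\o'\bigl[g',\det(g')^{-1},\lambda_i,(\lambda_i^M/\kappa_i)^{\pm1}\bigr].
\eqno{(\ref{frame.say}.4)}
$$
The group $H$ fixes $g$ and the $\lambda_i$. We may replace $F$ here by a larger
Galois extension.
\end{say}

The quotients $\Omega'/H$ can be wild. We control them as follows. Given vectors
$d_1,\dots,d_l$ with entries indexed by $H$, form the matrix whose columns are
the monomials in the $d_i$ with all exponents $<|H|$, multiplied entry by
entry. Its minors of size $|H|$ are called the {\it minors of the $d_i$}.

\begin{lem}\label{quot.lem}
Let a finite group $H$ act faithfully on a domain $R$. Assume that the image of
$$
R\otimes R\to\textstyle{\prod_{\sigma\in H}}R,\qquad
x\otimes y\mapsto(x\cdot\sigma y)_\sigma,
$$
is generated as an $R$-algebra by $d_1,\dots,d_l$, and that one of their
nonzero minors divides all the others. Then $R$ is finite and flat over $R^H$.
\end{lem}

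Proof. Each $d_i$ satisfies a monic equation of degree $|H|$. So, by Cramer's
rule, the image is free of rank $|H|$. Its spectrum is a closed subscheme of
$\spec R\times\spec R$ that is finite and flat over $\spec R$ and generically
the graph of the action. By flatness it is an equivalence relation. Its ring of
invariants is $R^H$, and \cite[Tag 03BM]{SP} applies. \qed

\section{Invariant toroidal models in characteristic $p$}

\begin{thm}\label{charp.thm}
On $S_j$, let $\psi$ be an invariant system and $\|\ \|$ an invariant norm. Let
$c\geq0$. Then there are $\Pi$ and an invariant system $f$ on $S_j\times\Pi$
such that $Z(f)$ dominates $Z(\psi)$ and, at every general point of codimension
$\leq c$, $Z(f)$ is toroidal and has a frame.
\end{thm}

The proof is by induction on $j$. We may multiply $\psi$ by any invariant
system. So we assume that it is divisible by $\psi_0\psi_1$ and satisfies
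(\ref{frame.say}.3).

\begin{say}[The case $j=1$]
Let $G$ be the Galois group of $F/k(S_1)$. By \cite{Lip} there is a regular
surface $B'$, projective over $S_1$ and with function field $F$, on which $E$ is
defined and $(t=0)$ has simple normal crossings. Cover $B'$ by finitely many
affine charts. On each, choose $k$-algebra generators $x_i$, equations $y_i$ of
the components of $(t=0)$, and a basis ${\mathbf e}$ of $E$. For each chart and
each subgroup $H\subset G$ consider the minors of
$$
(\sigma x_i)_\sigma,\quad(\sigma y_i/y_i)_\sigma\qtq{and the entries of}
({\mathbf e}^{-1}\sigma{\mathbf e})_\sigma.
\eqno{(*)}
$$
By (\ref{models.say}.4) and Corollary \ref{princ.cor}, we can enlarge $\psi$ so
that the following hold at each general point $b$ of $B:=Z(\psi)$. The
normalization in $F$ maps to $B'$, each of these sets of minors generates an
invertible fractional ideal on it, and $|t|=t^\dagger$. Enlarging $\psi$ again,
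we apply (\ref{frame.say}) with $\phi_1=|h|$,
$\phi_2=t^\dagger=\max\{|t|,r_t\}$, and $M$ divisible by $|G|$.

Since $\psi$ is $T$-invariant, it is a maximum of monomials in $t,h$. So $B$ is
a toric surface. The closure of $b$ is $T$-stable and $T$ acts nontrivially on
each component of $(h=0)$. Thus $b$ is the generic point of a component or the
intersection point of two of them.

The ring $\o'$ is a strict local ring of a normalized monomial blow-up of $B'$.
So it is toroidal, and it is generated over $\o$ by the $x_i$ and by Laurent
monomials in the $y_i$. It has as many boundary components as $\o$, so $H$
preserves each, and the $\sigma y_i/y_i$ are units. Taking norms shows that
$y_i^M$ is a unit times a Laurent monomial in $t,h$. Hence $y_i$ is a unit
$\nu_i$ of $\Omega'$ times a Laurent monomial in $\lambda_1,\lambda_2$.

By (\ref{frame.say}.4), $\Omega'$ is obtained from $\o'[g',\det(g')^{-1}]$ by a
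base change of toric monoids that adds the direct summand $\z^2$ to the group of
monomials. So it is log smooth over $\o'$, hence toroidal, and it has charts $Q$
consisting of monomials in $\lambda_1,\lambda_2$. Its ring is generated over
$\o'$ by such monomials, the $\nu_i^{\pm1}$ and the entries of $(g')^{\pm1}$.
Therefore Lemma \ref{quot.lem} applies with the vectors $(*)$, and
$\Omega'\to\Omega$ is finite and flat. The charts are $H$-invariant and
regularity of the quotient by $(Q^+)$ descends. Thus $\Omega$ is toroidal. \qed
\end{say}

\begin{say}[Preparing the induction step]\label{data.say}
Let $j\geq2$, $S:=S_{j-1}$ and $x:=v_j$. By \cite[Thms.~1.1, 1.5]{Tem10} there
are an alteration $S'\to S$ and a projective semistable curve $C'\to S'$, with a
morphism to $\p^1_S$, whose generic fiber is smooth and geometrically connected
and has function field $F\cdot k(S')$. Let $G$ be the Galois group of this field
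over $k(S')(x)$. Let $J'$ be the ideal (\ref{models.say}.4) of a set of
projective coordinates on $C'$.

Cover $C'$ by finitely many \'etale charts, each with an \'etale coordinate $z$
over $S'$ or an \'etale map to a standard node with coordinates $z,z'$. Fix
finitely many local bases ${\mathbf e}$ whose domains cover that of $E$. We
choose the following finite sets. Each is taken to be closed under conjugation.
\begin{enumerate}
\item ${\mathcal L}_1$ is a set of algebraic functions over $k(S)(x)$. It
contains each $z$ and, for all $z,{\mathbf e}$ and $H\subset G$, the nonzero
minors of $(\sigma z-z)_\sigma$ and the entries of
$({\mathbf e}^{-1}\sigma{\mathbf e})_\sigma$. Here all choices of conjugates
$\sigma z$ are allowed.
\item ${\mathcal A}\subset\overline{k(S)}$ contains $0$ and the roots, in $x$,
of the generators of $\psi, J, J'$. It also contains the zeros and poles of the
nonzero coefficients of the minimal polynomials of the members of
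${\mathcal L}_1$.
\item ${\mathcal L}_2$ consists of the functions $(z-z_0)/(z_0-z_1)$ and
$(z-z_0)^i m_1/m_2$. Here $z_0\neq z_1$ run through $0$ and the values of $z$ at
the points where $x\in{\mathcal A}$, the $m_1,m_2$ are minors as in (1), and
$|i|$ is at most the largest degree of such a minor in its entries
$\sigma z-z$.
\item ${\mathcal R}\subset\overline{k(S)}$ contains $0$ and the differences of
the members of ${\mathcal A}$, and has the following property. Let
$g\in{\mathcal L}_2$, $a\in{\mathcal A}$, and let $D(a,\varrho)$ be the point of
the Berkovich line given by the disc $|x-a|\leq\varrho$. By the Newton polygon,
for any valuation of $\overline{k(S)}$, the values of $|g|$ over $D(a,\varrho)$
are in a fixed finite list of monomials $|\kappa|\varrho^\beta$, where
$\kappa\in\overline{k(S)}$ and $\beta\in{\mathbb Q}$. If $\beta\neq0$, we
require that $\kappa^{-1/\beta}\in{\mathcal R}$.
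\end{enumerate}
By (4) and continuity, the sign of $\log|g|$ is constant along any path over the
points $D(a,\varrho)$, as long as $\varrho$ avoids the $|r|$ for
$r\in{\mathcal R}$. Viewing $\psi$ as an ideal, up to a power of $h$, set
$$
I:=\psi\cdot J\cdot J'\cdot\prod_{a\in{\mathcal A},\, r\in{\mathcal R}}N(x-a,r),
\quad\Theta:=I^{\sup}\qtq{and}\psi':=\psi_0^{a_0}\,\Theta\quad(a_0\gg0).
$$
Then $\psi'$ is an invariant system divisible by $\psi$. We apply
(\ref{frame.say}) to $\psi'$ and the single function $\phi_1=\Theta$. We take
$M$ divisible by $d!\,|G|$, where $d$ bounds the $x$-degrees of the generators
of $I$. Set $f:=(\psi'\chi)^M$.
\end{say}

\begin{prop}\label{nodal.prop}
Let $(s,x_1)$ be a valued point of $S_j$ at which $|I|=\Theta$. Let $C$ be the
normalized blow-up of $\A^1_{\o_K}$ in $\psi'(s,\cdot)$ and $\o$ its Henselian
local ring at the center of $x_1$. Form $\Omega$ over $\o$ as in
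(\ref{frame.say}). Then, over the closed point of $\o$, $\Omega$ is essentially
smooth over $\o_K$ or over $\o_K[\lambda,\lambda']/(\lambda\lambda'-\pi)$ for
some $\pi\neq0$.
\end{prop}

Proof. A sufficiently small translation of $s$ changes neither the hypothesis
nor the function $f(s,\cdot)$. So we may assume that $s$ embeds $k(S)$ in $K$.
We extend it to $\overline{k(S)}$ and lift it to $S'$. Recall that a point of a
normal $\o_K$-curve is smooth if its formal fiber is an open disc, and a node if
it is an open annulus \cite[\S2]{BL}.

\medskip
{\it Step 1. The formal fiber $U$ of $C$ that contains $x_1$ is an open disc or
an open annulus centered at some $a\in{\mathcal A}$. It contains no
$D(a,|r|)$ with $a\in{\mathcal A}$, $r\in{\mathcal R}$.}

Locally $\Theta=|\kappa|$, and $|I|\leq\Theta$ with equality at $x_1$. So
$I\o=(\kappa)$ and $|I|=\Theta$ on $U$. Every factor of $I$ is therefore
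principal and has no zeros on $U$. For the factors $N(x-a,r)$ this gives the
second assertion. In particular $U\cap{\mathcal A}=\emptyset$.

The set $U$ is an open disc with finitely many closed discs removed. Suppose a
removed disc $D$ misses ${\mathcal A}$. Take a slightly larger closed disc $D'$
that misses ${\mathcal A}$ and whose boundary point is in $U$. On $D'$ both
$|I|$ and $\psi_0$ are constant. By the maximum principle for $\psi'$, on $D'$
the function $\Theta$ is at most its boundary value, which is $|I|$. Since
$\Theta\geq|I|$, we see that $\psi'$ is constant on $D'$. This is impossible,
since $D$ corresponds to an exceptional component of $C$. So every removed disc
meets ${\mathcal A}$. If two of them contained $a$ and $a'$, then
$D(a,|a-a'|)$ would be in $U$. Hence there is at most one.

\medskip
{\it Step 2. Let $U'$ be a connected component of the preimage of $U$ in
$C'_K$. Then $U'$ is a disc or an annulus, according as $U$ is.}

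Let $H\subset G$ be the stabilizer of $U'$ and $\o'$ the corresponding factor
of the normalization of $\o$. Since $J$ and $J'$ are principal, one of the
${\mathbf e}$ is a basis over $\o'$, and $U'$ lies in a formal fiber $U''$ of
$C'$. One of the $z$ is in $\o'$ and identifies $U''$ with an open disc or with
an open annulus centered at $0$.

Let $U$ be a disc. By the choice of ${\mathcal A}$ and the Newton polygon, each
member of ${\mathcal L}_1$ that is defined on $U'$ has constant absolute value
there. Since $|z|$ is constant, $U'$ lies in an open disc of $U''$. On that disc
$x$ is a power series, so $U'$ is a disc.

Let $U$ be an annulus centered at $a$. On $U''$ we have
$|x-a|=\mbox{const}\cdot|z|^l\prod|z-z_i|$, where the $z_i$ are the zeros of
$x-a$, and $l=0$ if $U''$ is a disc. Consider the tree spanned by the $z_i$ and
the ends of $U''$. Suppose that $U'$ contains a branch point. We can write it as
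$D(z_0,|z_0-z_1|)$ with $z_0,z_1$ as in (\ref{data.say}.3), in such a way that
$|x-a|$ strictly decreases as we move from it towards $z_0$. The beginning of
this path lies over points $D(a,\varrho)\in U$, and along it
$|(z-z_0)/(z_0-z_1)|$ drops from 1. This contradicts the choice of
${\mathcal R}$. So $U'$ lies in an annulus on which $|x-a|$ is a monomial in one
$|z-z_0|$. Hence $U'$ is an annulus centered at $z_0$, and
$|x-a|=\mbox{const}\cdot|z-z_0|^{\pm|H|}$.

\medskip
{\it Step 3. The quotient.}

In the disc case let $y=\mbox{const}\cdot(z-z_0)$ identify $U'$ with the unit
disc. Then $\o'$ is a Henselization of $\o_K[y]$, $\o'=\o[y]$, and $\Theta$ is
constant. So $\Omega'$ is essentially smooth over $\o_K$. We use Lemma
\ref{quot.lem} with $(\sigma y-y)_\sigma$ and the entries of
$({\mathbf e}^{-1}\sigma{\mathbf e})_\sigma$. Their nonzero minors are constants
times members of ${\mathcal L}_1$. These have constant absolute values, so one
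divides all the others.

In the annulus case, $\o'=\o[y,y']$ is a Henselization of
$\o_K[y,y']/(yy'-\pi_1)$, where $y=\mbox{const}\cdot(z-z_0)^{\pm1}$ and $|y|$
increases with $|x-a|$. On $U$ we have $\Theta=|I|=\mbox{const}\cdot|x-a|^i$
with $1\leq i\leq d$, because of the factor $N(x-a,0)$. After rescaling
$\lambda$ by a constant, we thus have $|\lambda|^{M'}=|y|$ for the integer
$M'=M/(i|H|)$. Set $\nu:=\lambda^{M'}/y$, $\pi:=\pi_1^{1/M'}$ and
$\lambda':=\pi/\lambda$. Then $\Omega'$ is the base change to $\o'$ of
$$
\spec\o_K\bigl[\lambda,\lambda',\nu^{\pm1},g',\det(g')^{-1}\bigr]/
(\lambda\lambda'-\pi),\qtq{where}y=\lambda^{M'}/\nu,\ y'=\nu(\lambda')^{M'},
$$
and $H$ fixes $\lambda,\lambda'$. We use Lemma \ref{quot.lem} with
$\bigl((\sigma z-z)/(z-z_0)\bigr)_\sigma$ and the entries of
$({\mathbf e}^{-1}\sigma{\mathbf e})_\sigma$. The first of these generates the
same algebra as $(\sigma\nu/\nu)_\sigma$. The nonzero minors have no zeros on
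$U'$ and their ratios are in ${\mathcal L}_2$. By the choice of ${\mathcal R}$,
each ratio or its inverse is bounded by 1 on $U'$. So again one minor divides
all the others.

In both cases $\Omega'\to\Omega$ is finite and flat, and smoothness descends.
\qed

\begin{say}[End of the proof of Theorem \ref{charp.thm}]
We first define a norm on $S$. View $x$ as a coordinate on an extra factor
$\p^1$ and homogenize $f$ to a system $g$ on $S\times(\p^1\times\Pi)$. Apply
Lemma \ref{sup.lem} over $S$, and let $\bar f$ be the product of
$\psi_0^ag^{\sup}$ with the standard system on $\p^1$. It is invariant over $S$.
Since $f$ is invariant, $\bar f=\psi_0^af$ where $|x|\leq1$.

The generic fiber of $Z(\bar f)\to S$ is $\p^1\times\Pi$. By the reduced fiber
theorem \cite[3.5.5]{Tem10}, there is a generically \'etale alteration
$S''\to S$, which we take normal, such that the normalized main component
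$\bar Z''\to S''$ is flat with geometrically reduced fibers. Let $\o(1)$ be the
line bundle generated by $\bar f$. For $m\gg0$, $\o(m)$ is relatively very ample
and its push-forward $E_S$ is a vector bundle that commutes with base change.
Since the fibers are reduced, at a valued point $E_S$ consists of the forms $P$
such that $|P|\leq\bar f^m$ on the whole fiber. Therefore $E_S$ defines an
invariant norm on $S$. We choose its ideal $J_S$ and its field so that the
normalized blow-up maps to $S''$.

Apply the induction hypothesis to this norm and to a multiple of $\psi_0$ that
satisfies Corollary \ref{princ.cor} for $J_S$. We get $Z_S=Z(f_S)$. We claim
that $Z:=Z(ff_S)$ works. It is the open subset of $\bar Z:=Z(\bar ff_S)$ where
$x$ is finite. Let $z\in Z$ be a general point of codimension $\leq c$. It has a
frame by (\ref{frame.say}).

The image $z_S\in Z_S$ is general, so a finite cover of $\spec\o_{Z_S,z_S}$ maps
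to $S''$. The pull-back of $\bar Z''$ is then a finite cover of $\bar Z$ over
$\o_{Z_S,z_S}$. Thus $\bar Z\to Z_S$ is equidimensional there, and $z_S$ has
codimension $\leq c$. So $z_S$ is toroidal and has a frame for $E_S$. The frame
embeds the generic fiber in a projective space and gives a rational map from
$Z_S$ to the Hilbert scheme. This map is regular on a finite cover, hence
regular at $z_S$. The resulting flat family has geometrically reduced fibers and
smooth generic fiber, so it is normal. It has a finite cover in common with
$\bar Z$, so it equals $\bar Z$.

We conclude that $Z\to Z_S$ is flat at $z$, with geometrically reduced fibers.
In particular, its base change to a valued point centered at $z_S$ is the normal
model defined by $f(s,\cdot)$.

Let $z$ be the center of $(w^\dagger,\xi)$. There are $\gamma\in\Gamma$ and
$g\in I$ such that $|g(\gamma w^\dagger)|=\Theta(w^\dagger)$. Approximate
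$g\circ\gamma$, modulo a high power of $h$, by $g_1\in\o(S_j)$. Then
$|g_1|\leq\Theta$, with equality at one valued point centered at $z$, and hence
at all of them. So every valued point centered at $z$ satisfies the hypothesis
of Proposition \ref{nodal.prop} after applying $\gamma$. By invariance, $\gamma$
changes the model defined by $f(s,\cdot)$ only by rescaling $x$. Thus, at every
such point, this model is smooth over $\o_K$ or over $(\lambda\lambda'=\pi)$
with $\pi\neq0$.

If $Z\to Z_S$ is smooth at $z$, we are done. Otherwise choose functions
$y_1,\dots,y_l$ that are \'etale coordinates on the singular scheme of the fiber
through $z$. Then $Z\to Z_S\times\A^l$ is flat at $z$ and its fibers are nodal
curves. \'Etale locally it is therefore given by an equation $uu'=\kappa$, where
$\kappa$ is a function on the target. By the previous paragraph, this morphism
is smooth at the $K$-point of every valued point centered at $z$. So $\kappa$ is
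invertible off $(h=0)$, and hence a unit times a monomial. Thus $Z$ is log
smooth over $Z_S$ at $z$, and $z$ is toroidal. \qed
\end{say}

\section{Transfer to mixed characteristic}

Let $(A,\m)$ be a complete Noetherian local ring whose residue field $k$ has
characteristic $p$. Let $Y\subset\p^m_A$ be a normal, closed subscheme such that
$\m\o_Y$ is invertible and $Y$ is regular off its closed fiber. Let $W\to Y$ be
the $T$-torsor of pairs of generators of $\m\o_Y$ and of $\o_Y(1)$. The first
generator is a function $u_1$ on $W$, which plays the role of $h$ there.

\begin{thm}\label{local.thm}
For every $c$ there are a power $q$ of $p$, a product $\Pi^+$ of projective
spaces with a diagonal $T$-action, and a system $F$ on $W\times\Pi^+$ such that
\begin{enumerate}
\item $F$ consists of $T$-eigenvectors, where $\tau\in T$ acts on $W$ as
$\tau^q$, and
\item $Z(F)$ is toroidal at every point of codimension $\leq c$ over $\m$.
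\end{enumerate}
\end{thm}

\begin{say}[Jacobian bounds]\label{jac.say}
Let $u_2,\dots,u_N$ be the homogeneous coordinates of $Y$ together with the
quotients by $u_1$ of a set of generators of $\m$. These are $T$-eigenfunctions,
$W$ is open in $\spec R$ for $R:=A[u_1,\dots,u_N]$, and $\m R=u_1R$. In
particular $p\in u_1R$.

Let $C\to A$ be a Cohen ring. Denote a lift of the $p$-basis to $C$ again by
$b_\alpha$. The $(p,u_1)$-adic completion $P$ of the polynomial ring $C[u]$
surjects onto the $u_1$-adic completion of $R$. Let $f=(f_j)$ generate the
kernel, and let $l$ be the codimension of $(f=0)$. It is locally constant on the
closed fiber of $W$, and that fiber has dimension $N-l$.

Let $\varphi$ be the Frobenius lift with $\varphi(b_\alpha)=b_\alpha^p$ and
$\varphi(u_i)=u_i^p$. Put $\delta(g):=(\varphi(g)-g^p)/p$, and let $\partial f$
be the Jacobian matrix with respect to the $u_i$ and the $b_\alpha$. Write $I_l$
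for the ideal of minors of size $l$.

\medskip
{\it Claim \ref{jac.say}.1.} There is an $a\geq1$ such that, at every valued
point of $W$,
$$
|I_l(\partial f)|\geq|pu_1|^a\qtq{and}
\max\bigl\{|p|,\ \bigl|I_l\bigl(\delta f,(\partial f)^p\bigr)\bigr|\bigr\}
\geq|u_1|^a.
$$
Here the $p$th power is taken entry by entry.
\medskip

Proof. Let ${\mathfrak p}\subset P$ be a prime that contains the $f_j$ but not
$u_1$, and specializes to a point of $W$. By regularity, $l$ of the $f_j$ are
independent in ${\mathfrak p}/{\mathfrak p}^2$, localized at ${\mathfrak p}$.
The Jacobian criterion holds for $P[1/p]$ and for $P/p$ with our derivations;
apply \cite[\S30]{Mat} to the completions at closed points. If
$p\notin{\mathfrak p}$, this shows that $I_l(\partial f)\not\subset{\mathfrak p}$.
If $p\in{\mathfrak p}$, then $g\mapsto(\delta g,(\partial g)^p)$ is Frobenius
linear on ${\mathfrak p}/{\mathfrak p}^2$. It takes regular parameters
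$p,g_2,g_3,\dots$ to independent vectors, since $\delta(p)$ is a unit,
$\partial p=0$, and the $\partial g_i$ are independent. So
$I_l(\delta f,(\partial f)^p)\not\subset{\mathfrak p}$. The claim follows since
$P$ is Noetherian. \qed
\medskip

Set $a':=a(a+2)$ and fix a multiple $n\geq a'+2$ of $p-1$. We replace the $f_j$
by polynomials in $C[u]$ that agree with them modulo $(p,u_1)^{2n}$. Then
$f_j(u)\in u_1^{2n}R$, and the minors change by at most $|u_1|^{2n-1}$. We use
the notation of (\ref{rel.say}) with this $k$ and $n$, giving $v_i$ the weight of
$u_i$.
\end{say}

For a polynomial ring $R_0$ over $k[t]$, let ${\mathbb W}(R_0)$ be the ring of
Witt vectors of length $2n$ of its perfection. Put
$\omega:=1+[\epsilon]^{1/p}+\dots+[\epsilon]^{(p-1)/p}$.

\begin{lem}\label{witt.lem}
Every element of ${\mathbb W}(R_0)$ is congruent modulo $\omega$ to some
$\sum p^i[y_i]$ such that $|y_i|\leq\max\{|y_0|,|t|^{2n}\}$ for all $i$ and for
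every rank 1 valuation with $|R_0|\leq1$ and $|t|<1$.
\end{lem}

Proof. The Teichm\"uller coefficients of $\eta:=\omega-p$ are divisible by
$t^\theta$ for some $\theta>0$. Write $x=[x_0]+px'$, where
$x'=\sum p^{i-1}[x_i]$, and replace $x$ by the congruent element
$[x_0]-\eta x'$. For a given valuation, $\|x\|:=\max|x_i|$ is a
submultiplicative seminorm. If $|x_0|>|t|^\theta\|x\|$, then the new element
satisfies $\|x\|=|x_0|$, and this persists in all later steps. Otherwise $\|x\|$
is multiplied by at most $|t|^\theta$. So any number of steps $\geq2n/\theta$
suffices, for all valuations at once. \qed

\begin{say}[The problem in characteristic $p$]\label{flat.say}
We identify ${\mathbb W}(k[t,v])$ with the colimit of $C[t,v]/p^{2n}$ along
$\varphi$, where $\varphi(\epsilon)=\epsilon^p$ and $\varphi(v_i)=v_i^p$. By
Lemma \ref{witt.lem} write
$$
f_j(v)=d_j\,\omega+\textstyle{\sum_i}p^i[y_{ji}].
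\eqno{(\ref{flat.say}.1)}
$$
Choose a power $q_0$ of $p$ such that $y_{ji}^{q_0}\in k[t,v]$. Take new
variables $G_{ji}$ and set $g_j:=\sum_i p^i[G_{ji}^{1/q_0}]$. The matrix
$\bigl(g,d,\partial f(v)\bigr)$ over ${\mathbb W}(k[t,v,G])$ has finitely many
nonzero columns. Apply Lemma \ref{witt.lem} to each of its minors $\Delta$, to
get
$$
\Delta\equiv\textstyle{\sum_i}p^i[D_{\Delta,i}]\mod\omega,
\eqno{(\ref{flat.say}.2)}
$$
and choose a power $q_1$ of $p$ such that $D_{\Delta,i}^{q_1}\in k[t,v,G]$.
Substituting $G_{ji}=y_{ji}^{q_0}/h^{nq_0}$, we get fractional ideals on $S_N$
$$
{\mathfrak a}:=\bigl(h^{nq_0},\ y_{ji}^{q_0}\bigr)\qtq{and}
{\mathfrak b}_l:=\bigl(h^{a'q_1},\ D_{\Delta,i}^{q_1}:\Delta\mbox{ of size }l\bigr).
$$

We need one more set of data. Let $e$ be a power of $p$ such that $|h|^e$ is
less than all the radii. Let $x$ be one of $t,v_i,b_\alpha$, with radius $r_x$.
The values of $x$ at the points $\gamma(w+\delta)$ form a union of at most $e$
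discs of radius $r_x$, permuted transitively by isometries. For a polynomial $Q$
in one variable of degree $\leq e$, let $\|Q\|_x$ be its supremum on this union.
By Taylor's formula, $r_x^{-e}\|Q\|_x$ is an invariant system of linear forms in
the coefficients of $Q$. Let ${\mathfrak c}_x$ be the ideal of maximal minors of
these linear forms. Rescaling the variable of $Q$ shows that
${\mathfrak c}_{b_\alpha}$ does not depend on $\alpha$.

By Corollary \ref{princ.cor} and Theorem \ref{charp.thm}, there is an invariant
system $F^\flat$ on some $S_N\times\Pi$ with the following properties. Its model
$Z^\flat$ dominates $Z(\psi_0)$. The ideals
${\mathfrak a},{\mathfrak b}_l,{\mathfrak c}_x$ are principal at all general
points, and the general points of codimension $\leq c$ are toroidal. Replacing
$F^\flat$ by generators for the sections of a high power of $\o(1)$, we may
assume that it embeds $Z^\flat$.

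Now choose $q$, a power of $p$ that is large compared with these finitely many
data, including finitely many charts that cover the toroidal locus of $Z^\flat$.
Let $\varphi_q$ be the corresponding iterate of $\varphi$. Then choose a large
finite set $\Lambda$ of indices $\alpha$ and put
$$
k_1:=k^q(b_\alpha:\alpha\in\Lambda)\qtq{and}
C_1:=\varphi_q(C)[b_\alpha:\alpha\in\Lambda].
$$
Since $k$ is the union of such fields, we may assume that $Z^\flat$, its charts
and the above ideals are defined over $k_1$. We view them over $k_1$ from now
on. We may also assume that $\varphi_q$ takes all terms of (\ref{flat.say}.1--2)
into $C_1[t,v,G]/p^{2n}$. Finally, we may assume that for $\alpha\notin\Lambda$
we have $\partial f/\partial b_\alpha\equiv0$ modulo $p^{2n}$, and that
translating these $b_\alpha$ does not change $F^\flat$ modulo $h^q$.
\end{say}

\begin{say}[Approximate roots]\label{V.say}
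Let $\Phi_q$ be the cyclotomic polynomial. Adjoin to $W$ variables
$t,v_i,\beta_\alpha$ and $s_t,s_i,s_\alpha$, for $\alpha\in\Lambda$, subject to
$$
\Phi_q(1+t)=u_1^ns_t,\qquad v_i^q=u_i+u_1^ns_i,\qquad
\beta_\alpha^q=b_\alpha+u_1^ns_\alpha.
$$
This scheme is finite and flat over $W\times\A^{N'}$, with coordinates $s$,
where $N':=1+N+|\Lambda|$. Off $(u_1=0)$ it is an affine space over $W$ with
coordinates $t,v,\beta$. We work near $(u_1=0)$. There $h^q$ is a unit times
$u_1$, and $t^{q(p-1)/p}\in(u_1)$. So $t/h$ is integral. Adjoin it and call the
result $V$.

Taking $q$th roots gives $k_1\to\o_V/u_1$ with $b_\alpha\mapsto\beta_\alpha$.
This lifts uniquely to $\iota:C_1\to\o_V/u_1^{2n}$ such that
$\iota(b_\alpha)=\beta_\alpha$ for $\alpha\in\Lambda$ and
$\iota(b_\alpha^q)=b_\alpha$ otherwise. Using $\iota$ we lift any polynomial $g$
over $k_1$ to a function $\tilde g$ on $V$. For a Witt vector $x$ we write
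$x^{(q)}:=\iota\varphi_q(x)$. Thus $\omega^{(q)}=u_1^ns_t$, and $[y_{ji}]^{(q)}$
is the $(q/q_0)$th power of the lift of $y_{ji}^{q_0}$. For $g\in C[u]$, Taylor's
formula gives
$$
g(v)^{(q)}\equiv g(u)+u_1^n\,\partial g(u)\cdot s\mod u_1^{2n},
\eqno{(\ref{V.say}.1)}
$$
where the sum runs over the $s_i$ and the $s_\alpha$.

Let $w$ be a valued point of $V$. Choose $q$th roots of the $b_\alpha$ for
$\alpha\notin\Lambda$. This extends $\iota$ to $k\to\o_K/h^q$. Since
$p\in(h^q)$, the ring $\o_K/h^q$ is a quotient of $\o_{K^\flat}$, where
$K^\flat$ is the tilt of $K$. (In characteristic $p$, $K^\flat=K$.) Lifting, we
get a valued point $w^\flat$ of $S_N$ over $K^\flat$, which we call a {\it tilt}
of $w$. For $g\in k_1[t,v]$ we have $|\tilde g(w)|=|g(w^\flat)|$, unless both are
$\leq|h|^q$. We tilt points of $\Pi$ in the same way.

\medskip
{\it Claim \ref{V.say}.2.} Let $w_0$ be a valued point of $V$ with $s=0$. The
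valued points with the same image in $W$ are exactly the $\gamma(w_0+\delta)$,
given by the formulas of (\ref{rel.say}) with $\beta_\alpha$ in place of
$b_\alpha$.
\medskip

Proof. At $w_0$, $\epsilon$ is a root of $\Phi_q$, and
$|\epsilon^a-1|=|t|^{p^i}$ if $p^i<q$ exactly divides $a$. Suppose that $X$ has
distance $\varrho$ from the nearest root of $X^q-v^q$. Then
$$
|X^q-v^q|=\prod_{a\in\z/q}\max\{\varrho,|v||\epsilon^a-1|\}=
\max_i\bigl(\varrho^{1/p^i}|v|^{1-1/p^i}|t|^{i(p-1)/p}\bigr)^q.
$$
This is $\leq|h|^{nq}$ iff $\varrho\leq r(v)$. In the same way, at distance
$\varrho$ from its nearest root, $|\Phi_q|^{1/q}$ is the maximum of
$\varrho^{(p-1)/p}$ and of the $\varrho^{1/p^i}|t|^{(i(p-1)-1)/p}$ for $i\geq1$.
This gives $r_t$. \qed
\end{say}

\begin{say}[Descending the system]
Let $x$ be one of the $N'$ coordinates $t,v_i,\beta_\alpha$. Let $\Pi_x$ be the
projective space whose coordinates form $c+1$ groups, each consisting of $e+1$
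polynomials $Q$ and one scalar $\mu$. It carries the system
$r_x^{-e}\max\{\|Q\|_x,|\mu|\}$. Set $\Pi^+:=\Pi\times\prod_x\Pi_x$. Let
$\tilde F$ be the lift of $F^\flat$ to $V$, and let $F^+$ be the product of
$\tilde F$ with the lifts of the systems on the $\Pi_x$.

Each factor is invariant and has a lower bound that is independent of $q$ and
$\Lambda$. So its value at a point equals its value at a tilt. By
(\ref{V.say}.2), points in the same fiber over $W$ have equivalent tilts. Hence
$|F^+|$ is a function of the image in $W\times\Pi^+$. It is also $T$-invariant,
since $\tau w_0$ lies over $\tau^q$ times the image of $w_0$.

Let $F$ be the set of coefficients of the norm of a generic combination of the
members of $F^+$, taken from the finite flat cover $(s=0)$ to $W$. Then $|F|$ is
a power of $|F^+|$. By $T$-invariance we may replace $F$ by its homogeneous
parts, and we complete it to a system by (\ref{models.say}.3). This gives
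(\ref{local.thm}.1). Put $Z:=Z(F)$ and $Z^+:=Z(F^+)$. Then $Z^+$ is finite over
$Z\times\A^{N'}$ near $(u_1=0)$.

Let $z\in Z$ be a point over $\m$ of codimension $\leq c$. To prove that it is
toroidal, we may replace it by the generic point of its $T$-orbit. Choose a
valued point centered at $z$ that is injective on the function field. Lift it to
$(w_0,\xi)$ with $s=0$, and let $w:=\tau(w_0+\delta)$, with $\tau$ and $\delta$
generic as in (\ref{rel.say}). Let $z^+\in Z^+$ be the center of $(w,\tau\xi)$.
The reductions of the coordinates $s$ are algebraically independent over $k(z)$.
So $z^+$ is a generic point of the fiber over $z$, and it has the same
codimension as $z$. A tilt of $(w,\tau\xi)$ has a general point
$z^\flat\in Z^\flat$ as its center.

Theorem \ref{local.thm} now follows from the next two lemmas.
\end{say}

\begin{lem}\label{up.lem}
$Z^+$ is toroidal at $z^+$.
\end{lem}

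Proof. Let $\tilde Z$ be the closure defined by $\tilde F$ over $V$, before
normalizing. Let $\o$ be its local ring at the image $\tilde z$ of $z^+$. The
relations among the members of $F^\flat$ hold among their lifts up to errors
divisible by $h^{q-L_0}$, with $L_0$ independent of $q$. So we have a local
homomorphism
$$
\o_{Z^\flat,z^\flat}\to\o/h^L,
$$
where $L$ tends to infinity with $q$. The ideals
${\mathfrak a},{\mathfrak b}_l,{\mathfrak c}_x$ and the reciprocals of the radii
contain fixed powers of $h$. Hence their lifts are principal in $\o$. Each is
generated by any one of its given generators that has maximal absolute value at
$w$.

By (\ref{V.say}.1), $f_j(v)^{(q)}$ is divisible by $u_1^n$, and so is
$\omega^{(q)}$. Then (\ref{flat.say}.1) and Lemma \ref{witt.lem} show that
$|y_{ji}|\leq|h|^n$ at $w^\flat$. So $h^{nq_0}$ generates ${\mathfrak a}$, and
the lifts of the $G_{ji}$ are in $\o$. Dividing (\ref{flat.say}.1) by $u_1^n$, we
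get linear equations in $\o$
$$
g^{(q)}+d^{(q)}s_t-\partial f(v)^{(q)}\cdot s\equiv0\mod u_1^{n-1}.
\eqno{(\ref{up.lem}.1)}
$$

Let $l$ be the codimension (\ref{jac.say}) at the image of $z$. Among the minors
of size $l$ of $(d,\partial f(v))$, let $\Delta_0$ be one for which
$|\Delta_0^{(q)}|$ is largest at $w$. We claim that
$$
|\Delta_0^{(q)}|\geq|u_1|^{a'}.
\eqno{(\ref{up.lem}.2)}
$$
If $|p|\geq|u_1|^{a+1}$, this follows from the first bound in
(\ref{jac.say}.1). Otherwise apply $\delta$ to (\ref{flat.say}.1), to get
$$
\delta f_j(v)\equiv d_j^{\,p}\,\delta(\omega)\mod
\bigl(p,\omega,[y_{j0}],[y_{j1}]\bigr).
$$
At $w$, the image of the ideal on the right has absolute value $<|u_1|^a$. So the
second bound in (\ref{jac.say}.1) gives $|\Delta_0^{(q)}|^p\geq|u_1|^a$. This
proves the claim.

By (\ref{up.lem}.1), the minors of size $l$ that involve the column $g$ are no
larger than $\Delta_0$. Using (\ref{flat.say}.2) and Lemma \ref{witt.lem}, we
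conclude that $D_{\Delta_0,0}^{q_1}$ generates ${\mathfrak b}_l$. Set
$D:=[D_{\Delta_0,0}]^{(q)}\in\o$. It divides $u_1^{a'}$ and every
$[D_{\Delta,i}]^{(q)}$ of size $l$. Hence
$$
u_1^{n-1}\in(hD)\qtq{and}\Delta^{(q)}\equiv[D_{\Delta,0}]^{(q)}\mod hD.
$$
Apply Cramer's rule to the $l$ equations of (\ref{up.lem}.1) that correspond to
$\Delta_0$, and divide by $D$. Modulo $h$, this expresses $l$ of the variables
$s$ in terms of the others, with coefficients in $\o_{Z^\flat,z^\flat}$.

Now $\o/h$ is a localization of the algebra generated by $\o_{Z^\flat,z^\flat}$
and the $s$, because $u_i\equiv v_i^q$ and the image of $k$ is $\iota(k_1\cap k^q)$.
So, near $\tilde z$, the divisor $(h=0)$ of $\tilde Z$ is a closed subscheme of
the divisor $(h=0)$ of $Z^\flat\times\A^{N'-l}$. Both have pure dimension
$N-l+N'+\dim\Pi$. Therefore the two local rings have the same dimension.

Since the ${\mathfrak c}_x$ are principal in $\o$, the linear forms on each
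$\Pi_x$ span a free module. So, near $\tilde z$, $Z^+$ is the normalization of a
product of projective bundles over $\tilde Z$. It follows that $\tilde z$ has
codimension $\leq c$, and then so does $z^\flat$. Thus $z^\flat$ is toroidal. By
(\ref{tor.say}.1) so is $\tilde z$, and hence so is $z^+$. \qed

\begin{lem}
$Z^+\to Z$ is smooth at $z^+$.
\end{lem}

Proof. The point $z^+$ has codimension $\leq c$ in a product of projective
bundles. As in (\ref{frame.say}), for each $x$ we get polynomials
$Q_0,\dots,Q_e$, with coefficients in the function field of $Z$, that are
orthonormal for $\|\ \|_x$ at all valued points centered near $z^+$. By
(\ref{V.say}.2), $\|\ \|_x$ is the supremum over the $x$-coordinates of the
fiber. In particular the $Q_i(x)$ are regular at $z^+$.

Let $x_1,\dots,x_m$ be centers of the distinct discs, so $m\leq e$. Since the
discs are permuted transitively by isometries, a multiple of $\prod_i(X-x_i)$
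has norm 1 and has reduction of degree 1 on each disc. Similarly, a multiple of
$\prod_{i\neq j}(X-x_i)$ reduces to 1 on the $j$th disc and to 0 on the others.
So the reductions of the $Q_i$ separate the residue classes of all the discs.
Moreover, one of them has nonzero derivative on the disc containing $x(w)$. Let
$y_x$ be the corresponding function $Q_i(x)$.

Since $\delta$ is generic, the reductions of the $y_x$ are algebraically
independent over $k(z)$. So they define a morphism to $Z\times\A^{N'}$ that is
quasi-finite at $z^+$. It is generically separable. Let $B\subset B^+$ be the
corresponding finite extension of strict local rings. These are normal domains,
and $w$ gives an embedding $B^+\to\o_K$.

Any other $B$-embedding gives a valued point $w'$ in the same fiber over $Z$. It
has the same values of the $y_x$ and the same reductions of the $Q_i(x)$. So
$x(w')$ lies in the residue class of $x(w)$. On that class $y_x$ is injective,
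since its reduction has nonzero derivative there. Hence $w'=w$. The extension
therefore has degree 1, so $B=B^+$. \qed

\section{Proof of Theorems \ref{main.thm} and \ref{char.thm}}

Let $m$ be the product of the primes in $\Sigma$.

\begin{lem}\label{bertini.lem}
Let $Z$ be a quasi-excellent scheme of finite dimension with an ample line
bundle $L$, and let $Z_1,\dots,Z_l$ be regular, locally closed subschemes. After
finitely many base changes $\z\to\z[\zeta_\ell]$, for primes $\ell\notin\Sigma$,
there is a section $\sigma$ of a power of $L$ such that
$\sigma\notin\m_{Z_i,z}^2$ for every $i$ and every $z\in Z_i\cap(m=0)$.
\end{lem}

Proof. Let $U$ be a regular, integral, locally closed subscheme of $(m=0)$, of
characteristic $p$ and dimension $d$. Regular parameters $g_1,\dots,g_d$ at a
point of codimension $d$ are $p$-independent in the function field. After
shrinking $U$, the scheme $U[g_1^{1/p},\dots,g_d^{1/p}]$ is regular. Then the
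$dg_i$ are independent in $\Omega_U\otimes k(z)$ for every $z\in U$.

By Noetherian induction we can therefore stratify each $Z_i\cap(m=0)$ into such
$U$, and find sections $\sigma_1,\dots,\sigma_e$ of one power of $L$ with the
following property. At each point of each $U$, the vectors $(\sigma_i,d\sigma_i)$
span a space of dimension $>\dim U$. It suffices to find
$\sigma=\sum a_i^m\sigma_i$ that is not in $\m_{U,z}^2$ for any $U$ and $z$. Here
the $a_i$ are sections of a globally generated power $L'$ of $L$.

Let $A_1,\dots,A_e$ be the coordinates on the total space of $(L')^e$ over $U$.
Let $B_U$ be the set of points where $\sum A_i^m\sigma_i$ is in the square of the
maximal ideal. This is the singular locus of a hypersurface, so it is closed.
Since $p\mid m$, the function $A_i^m-a_i^m$ vanishes to order $\geq2$ at each
point of the section $A=a$. So $\sigma$ is as required if this section avoids
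every $B_U$.

On $B_U$ we have $\sum A_i^m(\sigma_i,d\sigma_i)=0$. Thus its fibers over $U$
have dimension $<e-\dim U$, and $\dim B_U<e$. Let $x_1,x_2,\dots$ be finitely
many generators of $L'$ and take $a_1=\sum_j\zeta_\ell^jx_j$. At each generic
point of each $B_U$, the equation $A_1=a_1$ is a nontrivial polynomial equation
for $\zeta_\ell$. So it fails for all large primes $\ell$, and then imposing it
lowers the dimension of every $B_U$. Repeat this with $a_2,\dots,a_e$. After $e$
steps nothing is left. \qed

\begin{say}[Proof of Theorem \ref{main.thm}]
By \cite[C.9]{TT}, $X$ is affine over a separated scheme of finite type over
$\z$. Apply Chow's lemma to the latter, pull back, and take the closure of a
closed point of the generic fiber. In this way we may assume that $X$ has an
ample line bundle.

For a projective alteration $Y\to X$, let $N(Y)$ be the intersection of $(m=0)$
with the image of the singular locus of $Y$. It is closed. Choose $Y$ so that
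$N(Y)$ is minimal. By \cite{Tem08}, after a blow-up centered in the singular
locus, $Y$ is regular at all points of characteristic 0. So it is enough to show
that $N(Y)$ is empty.

Suppose that $x$ is a generic point of $N(Y)$. We may assume that $Y$ is normal
and that the ideal of $\bar x$ is invertible on $Y$. Form the $T$-torsor
$W\to Y$ of generators of this ideal and of a relatively very ample line bundle.
Every proper generization of $x$ has characteristic 0 or lies in
$(m=0)\setminus N(Y)$. Since $X$ is quasi-excellent, the base change of $Y$ to
$A:=\hat\o_{X,x}$ satisfies the hypotheses of Theorem \ref{local.thm}. We apply
it with $c:=\dim Y$.

The module spanned by $F$ lies between two multiples, by powers of $u_1$, of the
module of all forms. So it is defined over $\o_{X,x}$, and it extends to a
$T$-stable coherent sheaf on $W$ with the same property. This gives a normal
$T$-scheme $Z$, projective over $W$, which is $W\times\Pi^+$ off $\bar x$ and
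whose base change to $A$ is $Z(F)$. By (\ref{tor.say}.1) it is toroidal at the
points of codimension $\leq c$ over $x$.

Let $P$ be the projective space on which $T$ acts with the weights $(0,0)$,
$(1,0)$ and $(0,1)$, each repeated $c+1$ times. Set
$$
Z':=(Z\times P)/T\qtq{and}d:=\dim\Pi^++\dim P.
$$
To form $Z'$, first divide by $\mu_q^2$, which acts trivially on $W$, and then
descend along the torsor $W\to Y$. Thus $Z'$ is projective over $Y$, with generic
fiber of dimension $d$. The group $\mu_q^2$ acts freely on $P$ outside linear
subspaces of codimension $c+1$. Let $B_1\subset Z'$ be the image of $Z$ times
these subspaces. Then $\dim B_1<d$, and $Z\times P\to Z'$ is a $T$-torsor off
$B_1$.

Therefore $Z'\setminus B_1$ is regular over $(m=0)\setminus N(Y)$. It is toroidal
over $x$, outside a closed subset $B_2$ of the fiber with $\dim B_2<d$.

Apply Lemma \ref{bertini.lem} $d$ times in succession. Each time, use the regular
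locus, the toroidal strata, and dense regular subsets of the closures of what
remains of $B_1\cap(m=0)$ and of $B_2$. The base changes are \'etale over
$(m=0)$. We get a complete intersection $Y_1$ that misses $B_1\cap(m=0)$ and
$B_2$. It is regular over $(m=0)\setminus N(Y)$. At its points over $x$ it is
toroidal and has codimension $d$.

The generic fiber of $Y_1\to X$ is not empty, so $Y_1$ has an irreducible
component $Y_2$ that dominates $X$. Since $Y_2$ has a point over $x$, it has
codimension $d$. So it is a projective alteration of $X$. Over $\o_{X,x}$ it is
toroidal, and hence it is resolved by a blow-up whose center lies over $x$. Let
$Y_3$ be the blow-up of the closure of this center. Then
$N(Y_3)\subset N(Y)\setminus\{x\}$, contrary to the choice of $Y$. \qed
\end{say}

\begin{say}[Proof of Theorem \ref{char.thm}]
Theorem \ref{main.thm} gives (\ref{char.thm}.3) $\Rightarrow$ (\ref{char.thm}.1),
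and (\ref{char.thm}.1) $\Rightarrow$ (\ref{char.thm}.2) is clear. For the last
implication we follow \cite[IV.7.9]{EGA}.

Let $X'$ be integral and finite over $X$, and let $Y\to X'$ be a regular
alteration. It is faithfully flat over a dense open subset of $X'$, which is
therefore regular. For $x\in X'$, the base change of $Y$ to $\hat\o_{X',x}$ is
regular along its closed fiber, hence everywhere. So the generic formal fiber of
$\o_{X',x}$ is regular, again by flat descent. Since this holds for every $X'$,
the scheme $X$ is quasi-excellent by \cite[IV.6.12.4, IV.7.3]{EGA}. \qed
\end{say}

\begin{thebibliography}{Tem17}

\bibitem[BL]{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Stable reduction and
uniformization of abelian varieties I}, Math. Ann. 270 (1985).

\bibitem[\v{C}es]{Ces} K.~\v{C}esnavi\v{c}ius, \emph{Macaulayfication of
Noetherian schemes}, Duke Math. J. 170 (2021).

\bibitem[CP]{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of
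arithmetical threefolds}, J. Algebra 529 (2019).

\bibitem[dJ96]{dJ96} A.~J.~de~Jong, \emph{Smoothness, semi-stability and
alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[dJ97]{dJ97} A.~J.~de~Jong, \emph{Families of curves and alterations},
Ann. Inst. Fourier 47 (1997).

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie
alg\'ebrique IV}, Publ. Math. IH\'ES 24 (1965).

\bibitem[HJ]{HJ} M.~Hochster and J.~Jeffries, \emph{A Jacobian criterion for
nonsingularity in mixed characteristic}, Amer. J. Math. 146 (2024).

\bibitem[ILO]{ILO} L.~Illusie, Y.~Laszlo and F.~Orgogozo (eds.), \emph{Travaux de
Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas
quasi-excellents}, Ast\'erisque 363--364 (2014).

\bibitem[Kat]{Kat} K.~Kato, \emph{Toric singularities}, Amer. J. Math. 116
(1994).

\bibitem[Kaw]{Kaw} T.~Kawasaki, \emph{On Macaulayfication of Noetherian
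schemes}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem[KeL]{KeL} K.~S.~Kedlaya and R.~Liu, \emph{Relative $p$-adic Hodge
theory: foundations}, Ast\'erisque 371 (2015).

\bibitem[KiL]{KiL} F.~Kir\'aly and W.~L\"utkebohmert, \emph{Group actions of
prime order on local normal rings}, Algebra Number Theory 7 (2013).

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Coherence of local and global hulls},
arXiv preprint (2015).

\bibitem[KV]{KV} A.~Kresch and A.~Vistoli, \emph{On coverings of
Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math.
Soc. 36 (2004).

\bibitem[Lip]{Lip} J.~Lipman, \emph{Desingularization of two-dimensional
schemes}, Ann. of Math. 107 (1978).

\bibitem[Mat]{Mat} H.~Matsumura, \emph{Commutative ring theory}, Cambridge Univ.
Press, 1986.

\bibitem[Niz]{Niz} W.~Nizio{\l}, \emph{Toric singularities: log-blow-ups and
global resolutions}, J. Algebraic Geom. 15 (2006).

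\bibitem[Poo]{Poo} B.~Poonen, \emph{Bertini theorems over finite fields}, Ann.
of Math. 160 (2004).

\bibitem[Sai]{Sai} T.~Saito, \emph{Frobenius--Witt differentials and
regularity}, Algebra Number Theory 16 (2022).

\bibitem[Sch]{Sch} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116
(2012).

\bibitem[SP]{SP} \emph{The Stacks Project}.

\bibitem[Tem08]{Tem08} M.~Temkin, \emph{Desingularization of quasi-excellent
schemes in characteristic zero}, Adv. Math. 219 (2008).

\bibitem[Tem10]{Tem10} M.~Temkin, \emph{Stable modification of relative curves},
J. Algebraic Geom. 19 (2010).

\bibitem[Tem17]{Tem17} M.~Temkin, \emph{Tame distillation and desingularization
by $p$-alterations}, Ann. of Math. 186 (2017).

\bibitem[TT]{TT} R.~W.~Thomason and T.~Trobaugh, \emph{Higher algebraic
$K$-theory of schemes and of derived categories}, The Grothendieck Festschrift
III, Birkh\"auser, 1990.

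\end{thebibliography}

\end{document}
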